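\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb,enumitem,geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{quest}[thm]{Question}
\newtheorem{fact}[thm]{Fact}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Ent}{\mathsf{H}}
\newcommand{\Inf}{\mathsf{I}}
\newcommand{\ent}{\mathsf{h}}
\newcommand{\info}{\mathsf{i}}
\newcommand{\spec}{\mathsf{s}}
\newcommand{\en}{\mathsf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\avg}{avg}
\newcommand{\step}[1]{\medbreak\noindent\textsc{#1}\ }

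\title[Exponential decay in the loop $O(n)$ model for all $n>2$]{Exponential decay of loop lengths in the loop $O(n)$ model for all $n>2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The loop $O(n)$ model gives weight $n$ to each loop and weight $x$ to each edge of a family of disjoint loops on the hexagonal lattice. Long loops are predicted to be exponentially rare whenever $n>2$, whatever the value of $x$. This was known for sufficiently large $n$, and for $x<1/\sqrt3+\eps(n)$. We prove the prediction in infinite volume for all real $n>2$ and all $x>0$: no periodic Gibbs measure has infinite paths, and the lengths of the loops surrounding a vertex have exponential tails, uniformly in $x$. The same bound holds on average over the vertices of a large domain with arbitrary boundary conditions. The threshold $n=2$ is optimal. The proof combines a height representation with entropy inequalities obtained by reflecting in the three families of lattice lines.
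\end{abstract}

\maketitle

\section{Introduction}

The planar spin $O(n)$ model, whose spins are unit vectors in $\R^n$, orders at low temperature when $n=1$ and has a phase with polynomially decaying correlations when $n=2$. For $n\ge3$, Polyakov \cite{Pol} predicted exponential decay at every temperature. This was proved in 2026 by OpenAI \cite{OAI} and by Ding, Huang and Yang \cite{DHY}; the latter work also treats an extension to real $n>2$ defined through loop soups.

The \emph{loop $O(n)$ model} of Domany, Mukamel, Nienhuis and Schwimmer \cite{DMNS} is a graphical counterpart of the spin model on the hexagonal lattice $\HH$. A \emph{loop configuration} is a set of edges of $\HH$ in which every vertex has degree $0$ or $2$. Its components are cycles, called \emph{loops}, and bi-infinite paths. A \emph{domain} is a finite connected induced subgraph of $\HH$ with connected complement.

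\begin{definition}
Let $n,x>0$, let $H$ be a domain and let $\zeta$ be a loop configuration. The measure $\Pr^\zeta_{H,n,x}$ gives each loop configuration $\omega$ which coincides with $\zeta$ outside $E(H)$ the probability
\[
\frac{x^{o_H(\omega)}n^{L_H(\omega)}}{Z^\zeta_{H,n,x}},
\]
where $o_H(\omega):=|\omega\cap E(H)|$ and $L_H(\omega)$ counts the loops which meet $E(H)$. A \emph{Gibbs measure} is a probability measure on loop configurations whose conditional law in each domain, given the configuration outside, is of this form.
\end{definition}

The two models are related through a truncated high-temperature expansion, which does not carry theorems from one to the other. Their phase diagrams are nevertheless expected to be similar; see the survey \cite{PS}.
\begin{itemize}
\item For $n\le2$, Nienhuis \cite{Nie} predicted a transition at $x_c(n)=1/\sqrt{2+\sqrt{2-n}}$, from which point on there should be loops at all scales. Large loops have been established at $x_c(n)$ for $1\le n\le2$ \cite{DGPS}, for $n=2$ and $1/\sqrt2\le x\le1$ \cite{GL}, and on the whole rectangle $1\le n\le2$, $1/\sqrt2\le x\le1$ \cite{GHZ}.
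\item For $n>2$, loop lengths should have exponential tails for every $x$. Duminil-Copin, Peled, Samotij and Spinka \cite{DPSS} proved this for $n\ge n_0$, with $n_0$ a large unspecified constant. For other $n>2$, exponential decay is known when $x$ is small \cite{Tag}; the best result, due to Glazman and Manolescu \cite{GM}, covers $x<1/\sqrt3+\eps(n)$.
\end{itemize}

\begin{quest}\label{quest}
Do loop lengths have exponential tails for all $n>2$ and all $x>0$?
\end{quest}

We answer this question in infinite volume. Two features of the problem restrict the available methods. No positive association is known when $x$ is large. Moreover, the region $n>2$ is believed to contain a line of critical points of hard-hexagon type \cite{GBW}, so the proof cannot go through exponential mixing.

\subsection{Results}

A measure is \emph{periodic} if it is invariant under a finite-index subgroup of the translations of $\HH$. A loop \emph{surrounds} a vertex which lies on it or in the bounded region that it encloses.

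\begin{thm}\label{thm:gibbs}
For every $n>2$ there exist $C,c>0$ such that the following holds. Let $x\in(0,\infty)$ and let $\Pr$ be a periodic Gibbs measure of the loop $O(n)$ model with edge weight $x$. Then $\Pr$-almost surely there are no infinite paths, and for any vertex $u$ and any $k\ge1$,
\begin{equation}\label{eq:decay}
\Pr(\text{some loop of length at least $k$ surrounds $u$})\le Ce^{-ck}.
\end{equation}
\end{thm}

The range of $n$ cannot be enlarged. For $1\le n\le2$ and $1/\sqrt2\le x\le1$, every translation-invariant Gibbs measure has infinitely many loops around every face \cite{GHZ}.

In finite volume, we obtain the bound on average over the vertex, for all boundary conditions. Write $|H|$ for the number of vertices of $H$ and $\partial H$ for the set of those having a neighbor outside $H$. Let $A_k(u)$ be the event that a loop of length $k$ surrounds $u$ or that the component of $u$ has at least $k$ edges.

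\begin{thm}\label{thm:domains}
For every $n>2$ there exist $C,c>0$ such that the following holds. Let $x\in(0,\infty)$, let $H_j$ be domains with $|\partial H_j|/|H_j|\to0$ and let $\zeta_j$ be arbitrary loop configurations. Then, for any $k\ge1$,
\[
\limsup_{j\to\infty}\frac1{|H_j|}\sum_{u\in V(H_j)}\Pr^{\zeta_j}_{H_j,n,x}(A_k(u))\le Ce^{-ck}.
\]
\end{thm}

Both theorems follow from a variational statement, which also covers the fully packed model $x=\infty$. For a periodic measure $\mu$ on loop configurations, let $\spec(\mu)$, $o(\mu)$ and $L(\mu)$ be the entropy, the number of edges and the number of loops per hexagon. Put
\[
\cF(\mu):=\spec(\mu)+o(\mu)\log x+L(\mu)\log n .
\]
When $x=\infty$, omit the middle term and consider only measures under which every vertex has degree $2$. A maximizer of $\cF$ is called an \emph{equilibrium measure}.

\begin{thm}\label{thm:equilibrium}
For every $n>2$ there exist $C,c>0$ such that, for any $x\in(0,\infty]$, every equilibrium measure has no infinite paths and satisfies \eqref{eq:decay}.
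\end{thm}

These results do not contain those of \cite{DPSS}. For large $n$, that paper gives the explicit bound $n^{-\alpha k}$ at \emph{every} vertex of a domain whose boundary fits one of the three ground states. We do not obtain such a pointwise finite-volume bound, and our constants are not explicit. Some restriction is unavoidable: \cite{DPSS} exhibits domains whose only fully packed configuration consists of long loops, so no pointwise bound can be uniform in both the domain and $x$. The same examples show that Theorem~\ref{thm:gibbs} fails at $x=\infty$.

\subsection{Overview of the proof}

Write $n=2\cosh\lambda$. We regard the loops as the level lines of a height function with positive local weights, in two ways. In the first, which is the representation of Baxter, Kelland and Wu \cite{BKW}, the height increases on entering a loop with probability $e^\lambda/n$. In the second, an instance of Pasquier's construction \cite{Pas}, it moves from $j$ to $j\pm1$ with probability proportional to $\cosh(\lambda(j\pm1))$. This walk has the bounded harmonic function $\tanh(\lambda j)$. We thus have a \emph{bounded} field whose mean remembers the height outside any number of nested loops. It is non-constant precisely because $n>2$.

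The main lemma is a form of Gaussian domination \cite{FSS} whose constant is small when the field fluctuates little at some fixed scale. By the ergodic theorem, a bounded field always has such a scale. Hence, the cost per $R\times R$ block of making it vary macroscopically at scale $R$ tends to infinity with $R$. Infinite paths at spacing $R$ can be relabelled to produce such a variation, so their cost per block also tends to infinity. A recursion over scales transfers this to paths of diameter $R$, and a Peierls argument finishes the proof.

The usual proof of Gaussian domination needs reflections through bonds, whereas our weights are only symmetric under reflections through lines of sites. In its place we use that there are three families of such lines. Gluing reflected triangles shows that, in a state of nearly maximal free energy, a line carries almost no long-range information. It follows that such a state is nearly symmetric in every line, and we play these symmetries against one another.

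Several ingredients have precedents. Ray and Spinka \cite{RS} used the drift in the first representation to prove discontinuity of the random-cluster transition for $q>4$. Crossing probabilities are related to the cost of a small slope in the work of Duminil-Copin, Karrila, Manolescu and Oulamara \cite{DKMO} on the six-vertex model. Gluing conditionally independent reflected copies comes from work on Sidorenko's conjecture \cite{Sze,CL}. Lemma~\ref{lem:chess} is an entropic version of the chessboard estimate \cite{FILS}, which Hadas and Peled \cite{HP} extended to periodic Gibbs measures on the square lattice.

\subsection{Lattice and entropy notation}\label{sec:notation}

The hexagons of $\HH$ are the \emph{sites} of the triangular lattice $\T:=\Z+e^{i\pi/3}\Z$, and the vertices of $\HH$ are its \emph{faces}. The area $|A|$ of a union of faces is half their number, so that there is one site per unit area. A \emph{line} is a straight line made of edges of $\T$. The horizontal lines are $\ell_j$, $j\in\Z$, with $0\in\ell_0$, and $S_{j,j'}$ is the closed \emph{slab} between $\ell_j$ and $\ell_{j'}$. Statements about horizontal lines apply to the other two directions by symmetry.

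We write $\Ent$ and $\Inf$ for Shannon entropy and mutual information. For stationary finite-valued processes, we use entropy rates conditional on invariant $\sigma$-fields, with their standard properties \cite{Dow,Geo}. They obey the chain rule, are affine under ergodic decomposition, and are the infima of the normalized block entropies. In particular, the rate of one finite-valued process given another is upper semicontinuous in the joint law. We also note that if $Y$ is countably valued and $X_1,X_2,\dots$ take values in a fixed finite set, then
\begin{equation}\label{eq:countable}
\Inf(Y;X_1,\dots,X_m\mid\cG)=o(m),
\end{equation}
uniformly in the $\sigma$-field $\cG$. This follows by truncating $Y$ to finitely many values.

\subsection{Organization of the article}

Section~\ref{sec:main} introduces the height representation and proves the main lemma, Lemma~\ref{lem:main}. The theorems are derived in Section~\ref{sec:theorems}, and Section~\ref{sec:discussion} lists open problems. Three routine facts are proved in the appendix.

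\section{Labels, states and reflections}\label{sec:main}

We fix $n=2\cosh\lambda$ with $\lambda>0$, and $x\in(0,\infty]$. Until Section~\ref{sec:decay}, constants may depend on both.

\subsection{Definitions}

A \emph{labelled configuration} is a pair $\sigma=(\nabla,\kappa)$. Here $\nabla(z,z')=h(z')-h(z)\in\{0,\pm1\}$ is the gradient along the edges of $\T$ of a \emph{height function} $h$, defined up to an additive constant. The \emph{label} $\kappa\colon\T\to\Z\cup\{\pm\infty\}$ satisfies $\kappa(z')=\kappa(z)+\nabla(z,z')$. Thus either $\kappa-h$ is constant, or $\kappa\equiv+\infty$, or $\kappa\equiv-\infty$. Labelled configurations form a compact space, on which the isometries of $\T$ act by precomposition with $h$ and $\kappa$. The edges of $\HH$ dual to those with $\nabla\ne0$ form a loop configuration $\omega$. An \emph{orientation} of a component of $\omega$ is a choice of its higher side.

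A face on which $h$ is constant has weight $1/(1+x)$. In any other face, one corner $z'$ differs in height from the other two. If $z$ is one of the latter, the weight of the face is
\[
\frac{x}{1+x}\left(\frac{\cosh\lambda\kappa(z')}{\cosh\lambda\kappa(z)}\right)^{1/6},
\]
where the ratio is read as $e^{\pm\lambda\nabla(z,z')}$ if $\kappa\equiv\pm\infty$. When $x=\infty$, faces of the first kind are forbidden. The weights are continuous and invariant under all isometries. The weight $w_A$ of a union of faces $A$ is the product of their weights.

Apart from the factors involving $x$, the weight of a path of $\omega$ depends only on the labels on its two sides, its orientation and its total turning angle. It equals $1$ when this angle is zero.

\begin{fact}\label{fact:turning}
A simple polygonal arc in a convex polygon, with both ends on the boundary, turns in total by at most $6\pi$. A path of $\HH$ which crosses a slab from one boundary line to the other has total turning zero.
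\end{fact}

\begin{definition}[state, deficit]
A \emph{state of period $r$} is a random labelled configuration $\sigma$ together with a $\sigma$-field $\cG$, on a standard probability space carrying a measure-preserving action of $r\T$ which translates $\sigma$ and preserves $\cG$. Let $\spec$ be the entropy of $\nabla$ per site given $\cG$, and let $\en$ be the expected logarithmic weight per unit area. Let $f$ be the supremum of $\spec+\en$ over all states. The \emph{deficit} of a state is
\[
d:=f-\spec-\en\ \ge\ 0 .
\]
A state is \emph{oriented} if $\kappa\equiv+\infty$.
\end{definition}

One should think of $\cG$ as side information. When none is specified, it is trivial. The next two facts relate states to the loop model and to partition functions.

\begin{fact}\label{fact:lift}
Any state in which $\omega$ has law $\mu$ satisfies $d\ge\sup\cF-\cF(\mu)$. Equality holds for the following two lifts of $\mu$.
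\begin{enumerate}[label=(\alph*)]
\item Take $\kappa\equiv+\infty$. Independently, make the inside of each loop higher with probability $e^\lambda/n$, and orient each infinite path by a fair coin.
\item Suppose that infinite paths exist almost surely, and that the regions into which they cut the plane carry integer labels, jointly periodic with $\omega$ and differing by one across each path. On entering a loop from a site labelled $j$, independently assign the label $j\pm1$ with probability $\cosh(\lambda(j\pm1))/(n\cosh\lambda j)$.
\end{enumerate}
\end{fact}

\begin{fact}\label{fact:pressure}
Let $\Lambda$ run through triangles or rectangles with inradius tending to infinity. The total weight of the configurations in $\Lambda$ with a prescribed label at one site is at most $e^{(f+o(1))|\Lambda|}$. If the weight is multiplied by the exponential of a periodic sum of local functions of $\nabla$, the same holds with $f$ replaced by the supremum of $\spec+\en$ plus the mean of that sum per site. If the prescribed label is $+\infty$, the supremum may be restricted to oriented states.
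\end{fact}

We shall often use two operations on states. The first is \emph{randomizing the origin}. If $r'$ divides $r$, we translate by a uniform element of $r'\T/r\T$ and add this element to $\cG$. The period becomes $r'$, while the deficit and all spatial averages are unchanged.

The second is \emph{adding marks}. Suppose that finite-valued marks $\eta$ are placed at a stationary $\cG$-measurable set of locations of density $\rho$, and are conditionally independent given $\sigma$ and $\cG$. Adding them to $\cG$ increases the deficit by the conditional mutual information per site between $\eta$ and $\sigma$. For any fixed law $\pi$ on the set of marks, this is at most
\begin{equation}\label{eq:marks}
\rho\cdot\E\big[\text{relative entropy, with respect to $\pi$, of the law of a mark given $\sigma$ and $\cG$}\big].
\end{equation}

In entropies, a subset of the plane stands for the restriction of $\sigma$ to it. If $A$ is a finite union of parallel lines and slabs, $\ent(A\mid\cdot)$ denotes the entropy of $\nabla$ on $A$ per unit length, and $\info(A;\cdot):=\ent(A)-\ent(A\mid\cdot)$. On a connected set, the labels are determined by $\nabla$ and a single label. By \eqref{eq:countable}, it therefore makes no difference to any rate whether the labels are included in the conditioning.

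\subsection{Statement of the main lemma}

Let $\Phi$ be one of the two fields
\[
h\qquad\text{and}\qquad\varphi:=\tanh(\lambda\kappa).
\]
Fix a scale $r\ge1$ and let $X_r(z)$ be the average of $\Phi$ over the sites at graph distance less than $r$ from $z$. The vectors
\[
v_1:=\sqrt3\,e^{i\pi/2},\qquad v_2:=\sqrt3\,e^{i\pi/6},\qquad v_3:=\sqrt3\,e^{5i\pi/6}
\]
belong to $\T$, are normal to the three families of lines, and satisfy $v_1=v_2+v_3$. A \emph{bond in direction $j$} is a pair $b=(z,z+rv_j)$ with $z\in r\T$, and its \emph{increment} is
\[
J_b:=X_r(z+rv_j)-X_r(z).
\]
This is a continuous function of $\sigma$ within distance $3r$ of the midpoint of $b$. The perpendicular bisector of $b$ is a line of $r\T$, and reflecting $\sigma$ in it changes the sign of $J_b$.

Given a state of period $r$, a \emph{pattern} is a stationary $\cG$-measurable family $\xi_b\in[-1,1]$ indexed by the bonds. We write $\langle\xi J\rangle$ and $\langle|\xi|\rangle$ for the sums of $\E[\xi_bJ_b]$ and of $\E|\xi_b|$ over the three bonds $(0,rv_j)$. Define
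\[
V_r:=\max_b\E J_b^2\qquad\text{and}\qquad\psi_r(g):=\sup\big(g\langle\xi J\rangle-r^2d\big),\quad g\ge0,
\]
the supremum being over all states of period $r$ and all patterns. The function $\psi_r$ is convex, non-decreasing and at most a constant multiple of $g$.

A bound $\psi_r(g)\le Gg^2$ for all $g$ is equivalent to $\langle\xi J\rangle\le2\sqrt{Gr^2d}$. The main lemma says that such a bound improves itself on states for which $V_r$ is small compared with $G$.

\begin{lemma}\label{lem:main}
For every $\eps>0$ there exists $\delta>0$ such that for every $r\ge1$ there exists $D_*>0$ with the following property. Let $G>0$ and $0<D\le D_*$, and suppose that
\[
\psi_r(g)\le Gg^2\qquad\text{for all }g\ge\sqrt{D/G}.
\]
Then every state of period $r$ with $r^2d\le D$ and $V_r\le\delta G$ satisfies $\langle\xi J\rangle\le\eps\sqrt{GD}$ for all patterns~$\xi$.
\end{lemma}

\subsection{Stacking slabs}\label{sec:stack}

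Suppose that $(\sigma,\cG)$ is invariant under a non-zero horizontal translation. Let $(j_m)_{m\in\Z}$ be a periodic sequence of integers with $j_m\ne j_{m+1}$, called the \emph{itinerary}. Conditionally on $\cG$, we build a new configuration as a Markov chain of slabs, placed one on top of another. The $m$th slab is a copy of the slab between $\ell_{j_m}$ and $\ell_{j_{m+1}}$, moved vertically, and turned upside down if $j_{m+1}<j_m$. Its bottom line is supplied by the preceding slab, and the rest is sampled from the conditional law given $\cG$ and $\ell_{j_m}$.

Every slab has the same joint law with $\cG$ as its original, and contributes $\ent(\text{slab}\mid\ell_{j_m},\cG)$ to the entropy. Letting vertical translations act trivially on $\cG$, we obtain a state. We may also use an itinerary made of independent identically distributed blocks of equal height, in which case we add it to $\cG$.

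Consider a state of period $r$ and a positive multiple $t$ of $r$. Conditioning on the whole lower half-plane can only decrease entropy, so
\begin{equation}\label{eq:lower}
\ent(S_{0,t}\mid\ell_0,\cG)\ge t\spec=t(f-\en-d).
\end{equation}
By periodicity, the left-hand side equals $\ent(S_{0,t}\mid\ell_t,\cG)$. Hence \emph{stacking along an itinerary in $r\Z$ does not increase the deficit}. Stacking along $0,t,0,t,\dots$ with no side information, and using the definition of $f$, gives
\begin{equation}\label{eq:upper}
\ent(S_{0,t}\mid\ell_0)\le t(f-\en).
\end{equation}
Subtracting \eqref{eq:lower} from \eqref{eq:upper}, we obtain
\begin{equation}\label{eq:slab-info}
\info(S_{0,t};\cG)\le\info(\ell_0;\cG)+td.
\end{equation}

Our first application is a chessboard estimate. The faces of $L\T$ will be called \emph{tiles}. Let $F$ be a continuous function of the configuration in one tile $\Delta$. Repeated reflection in the sides of the tiles transports $F$ unambiguously to every tile. Writing $\avg$ for the expected value per tile, we set
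\[
\cP(F):=\sup_{\text{states}}\big(\avg F-|\Delta|\,d\big).
\]
Note that $\cP(0)=0$.

\begin{lemma}\label{lem:chess}
Consider a state in which every tile $\Delta$ carries a continuous function $F_\Delta$ of the configuration in $\Delta$. Suppose that these functions are chosen in a periodic $\cG$-measurable way from a family which is finite up to translations. Then
\[
\avg\big(F_\Delta-\cP(F_\Delta)\big)\le|\Delta|\,d.
\]
\end{lemma}

\begin{proof}
By randomizing the origin, we may assume that the period is $L$. Say that two adjacent tiles \emph{match} if their functions are mirror images, and let $q$ be the density of adjacent pairs which do not match. By symmetry, we may assume that the pairs separated by horizontal lines account for at least a third of $q$. Stack along $0,L,0,L,\dots$, reflect the functions together with the slabs, and randomize the origin. This preserves the left-hand side, does not increase $d$, and replaces $q$ by at most $2q/3$.

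Iterate this operation. In the resulting states, keep only the choice of functions as side information, which does not increase $d$, and pass to a weak limit. By upper semicontinuity of entropy, the limit has deficit at most $d$. It has the same left-hand side, and all its adjacent tiles match. Its functions therefore form one of finitely many reflected arrangements, and conditionally on each of them the inequality holds by the definition of $\cP$.
\end{proof}

\subsection{A line carries no information}

Let $\iota(d)$ be the supremum of $\info(\ell_0;\cG)$ over the states of period $1$ with deficit at most $d$.

\begin{prop}\label{prop:line}
We have $\iota(d)\to0$ as $d\to0$.
\end{prop}

The proof rests on an inequality for triangles. Let $\Delta$ be a triangle bounded by lines, with sides $a,b,c$. For a random configuration in $\Delta$ taking finitely many values, put
\[
\Gamma(\Delta):=\Ent(\Delta)+\E\log w_\Delta-f|\Delta|-\tfrac12\big(\Ent(a)+\Ent(b)+\Ent(c)\big).
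\]
Labels are included in these entropies.

\begin{lemma}\label{lem:triangle}
We have $\Gamma(\Delta)\le0$. Moreover, for any finite-valued random variable $W$,
\begin{equation}\label{eq:triangle}
\Inf(\Delta;W)\le3\,\Inf(\Delta;W\mid a)+3\,\Inf(\Delta;W\mid b)-8\,\Gamma(\Delta).
\end{equation}
\end{lemma}

\begin{proof}
We build a configuration in a triangle $\Delta^+$ of twice the size by attaching a reflected copy of $\Delta$ to each side. Independently, the copy $\Delta_a$ is sampled from the conditional law given $(a,W)$, the copy $\Delta_b$ from that given $(b,W)$, and the copy $\Delta_c$ from that given $c$ alone. With $\Theta:=\Delta\cup\Delta_a\cup\Delta_b$, we have
\[
\Ent(\Delta^+)=\Inf(\Theta;W)+3\Ent(\Delta\mid W)-\Ent(a\mid W)-\Ent(b\mid W)+\Ent(\Delta)-\Ent(c).
\]
One side of $\Delta^+$ consists of the copy of $b$ in $\Delta_a$ and the copy of $a$ in $\Delta_b$. Its entropy is at most $\Inf(\Theta;W)+\Ent(a\mid W)+\Ent(b\mid W)$. The other two sides have entropies at most $\Ent(a)+\Ent(c)$ and $\Ent(b)+\Ent(c)$. The area and the expected logarithmic weight are multiplied by four. Since $\Inf(\Theta;W)\ge\Inf(\Delta;W)$, we get
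\begin{equation}\label{eq:doubling}
\Gamma(\Delta^+)\ge4\Gamma(\Delta)+\tfrac12\Inf(\Delta;W)-\tfrac32\Inf(\Delta;W\mid a)-\tfrac32\Inf(\Delta;W\mid b).
\end{equation}
Iterating $j$ times with $W$ constant gives a triangle with $\Gamma\ge4^j\Gamma(\Delta)$. Its central triangle keeps the original law, so Fact~\ref{fact:pressure} bounds its value of $\Gamma$ from above by $o(4^j)$. Thus $\Gamma(\Delta)\le0$. Applying this to $\Delta^+$ in \eqref{eq:doubling} gives \eqref{eq:triangle}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:line}]
Assume that there are states of period $1$ with $d\to0$ and $\info(\ell_0;\cG)\ge\eps>0$. We shall construct a triangle which violates \eqref{eq:triangle}.

\step{Step 1: distant lines share information.}
Put $c_t:=\ent(S_{0,t}\mid\ell_0,\ell_t)$. By \eqref{eq:lower}, each of our states satisfies
\[
t(f-\en-d)\le\ent(S_{0,t}\mid\ell_0,\cG)\le\ent(\ell_0\mid\cG)+c_t\le\ent(\ell_0)-\eps+c_t.
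\]
Let $\mu$ be a subsequential weak limit of the laws of $\sigma$. By upper semicontinuity, $\mu$ has deficit zero and satisfies $t(f-\en)\le\ent(\ell_0)-\eps+c_t$. By \eqref{eq:lower} and \eqref{eq:upper}, it also satisfies
\begin{equation}\label{eq:exact}
t(f-\en)=\ent(S_{0,t}\mid\ell_0)=\ent(\ell_0)-I_t+c_t,\qquad\text{where }I_t:=\info(\ell_0;\ell_t).
\end{equation}
Thus $I_t\ge\eps$ for all $t$. As $I_t$ is bounded, $\liminf t(I_t-I_{t+1})\le0$. From now on, $t$ tends to infinity along a sequence on which $I_t-I_{t+1}\le o(1/t)$.

Fix a large integer $N$, and put $m:=Nt$ and $M:=2m$. The constants in $O(t)$ below do not depend on $N$, provided that $t$ is large in terms of $N$. All entropies of bounded sets are taken conditionally on $\kappa(0)$. This makes them finite, and Lemma~\ref{lem:triangle} applies to the conditional laws. Conditioning instead on the label of a site at distance $O(M)$ changes them by $O(\log M)=o(t)$, so we may use translation invariance up to such errors. In particular, the entropy of a horizontal segment of length $l\in[t,M]$ is $l\,\ent(\ell_0)+o(t)$.

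\step{Step 2: the information is local.}
Let $Q$ be a lattice parallelogram with top side $U:=[0,m]\subset\ell_0$ and bottom side on $\ell_{-t}$. Let $W$ be the restriction of $\nabla$ to the bottom side. Cut $Q$ into a chain of $2N$ triangles of side $t$. By submodularity, $\Ent(Q)$ is at most the sum of their entropies minus the entropies of the sides which they share. Since each triangle has $\Gamma\le0$,
\[
\Ent(Q)\le mt(f-\en)+m\,\ent(\ell_0)+O(t).
\]
On the other hand, $\Ent(Q\mid U,W)\ge mc_t$. By \eqref{eq:exact}, it follows that $\Ent(U,W)\le m(2\ent(\ell_0)-I_t)+O(t)$, that is,
\begin{equation}\label{eq:local}
\Inf(U;W)\ge mI_t-O(t).
\end{equation}

\step{Step 3: making the information travel vertically.}
Let $\cW$ be generated by $\nabla$ on $\ell_{-t}$. Stack $\mu$ along the itinerary $0,1,0,1,\dots$ with side information $\cW$. The two kinds of slab contribute
\[
\ent(S_{0,1}\mid\ell_0,\cW)\ge f-\en\qquad\text{and}\qquad\ent(S_{0,1}\mid\ell_1,\cW)=\ent(S_{0,1}\mid\ell_0,\cW)-(I_t-I_{t+1}).
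\]
The new state thus has deficit $d_t=o(1/t)$, and we work in it from now on. Each of its even lines has the same joint law with $\cW$ as $\ell_0$ had under $\mu$.

Let $\Delta$ be the upward triangle with base $a=[0,M]$, left side $b$ and right side $c$. Let $\Delta'$ be the downward triangle on the other side of $b$, with top side $a'$ and left side $c'$. The side $a$ contains $U$, and $a'$ contains the vertical translate of $U$ to $\ell_M$. By \eqref{eq:local},
\begin{equation}\label{eq:know}
\Inf(a;W)\ge mI_t-O(t)\qquad\text{and}\qquad\Inf(a';W)\ge mI_t-O(t).
\end{equation}
We also have $\Ent(W\mid S_{0,M})\ge m\,\ent(\cW\mid S_{0,M})$, and \eqref{eq:slab-info} gives $\info(S_{0,M};\cW)\le I_t+Md_t$. Hence
\begin{equation}\label{eq:know-all}
\Inf(\Delta\cup\Delta';W)\le mI_t+o(t).
\end{equation}

\step{Step 4: the contradiction.}
The horizontal translates of $\Delta\cup\Delta'$ by multiples of $M$ tile $S_{0,M}$. By \eqref{eq:lower} and the chain rule,
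\[
M\ent(\ell_0)+M^2(f-\en-d_t)\le M\ent(S_{0,M})\le\Ent(\Delta'\mid c')+\Ent(\Delta\mid b)-\Inf(\Delta;\Delta'\mid b).
\]
As $c'$ is a translate of $c$, this rearranges to $\Gamma(\Delta)+\Gamma(\Delta')\ge\Inf(\Delta;\Delta'\mid b)-o(t)$. Both terms on the left are non-positive, so
\[
\Gamma(\Delta)\ge-o(t)\qquad\text{and}\qquad\Inf(\Delta;\Delta'\mid b)=o(t).
\]
By \eqref{eq:know} and \eqref{eq:know-all}, both $\Inf(\Delta;W\mid a)$ and $\Inf(\Delta;W\mid\Delta')$ are $O(t)$. Consequently,
\[
\Inf(\Delta;W\mid b)\le\Inf(\Delta;\Delta'\mid b)+\Inf(\Delta;W\mid\Delta')=O(t).
\]
The right-hand side of \eqref{eq:triangle} is thus $O(t)$, while the left-hand side is at least $\eps Nt-O(t)$. This is impossible for large $N$.
\end{proof}

We deduce that a state with small deficit is nearly symmetric.

\begin{lemma}\label{lem:symmetry}
Consider a state of period $r$ and let $N\ge1$. Let $Y$ be a bounded function of $\cG$ and of the configuration in a part of $S_{-2r,2r}$ of horizontal extent at most $7Nr$. Suppose that $Y$ changes sign when $\sigma$ is reflected in $\ell_0$, with $\cG$ held fixed. Then, for an absolute constant $C$,
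\[
(\E Y)^2\le C\big(Nr^2d+r\,\iota(d)\big)\,\E Y^2.
\]
\end{lemma}

\begin{proof}
Let $(s_j)_{j\in\Z}$ be independent uniform signs. Stack along the itinerary whose $j$th block is $0,-2rs_j,2rs_j,0$, and randomize the origin. The resulting state has period $1$ and deficit at most $d$. Each block has height $8r$, and its middle slab is a copy of $S_{-2r,2r}$, reflected if $s_j=-1$.

Consider a non-horizontal slab $S$ of horizontal width $20Nr$. In the middle slab of block $j$, it contains the support of a translate $Y_j$ of $Y$, where the horizontal shift lies in $r\Z$ and is applied to $\cG$ as well. Then $\E[s_jY_j]=\E Y$ and $\E Y_j^2=\E Y^2$. Let $\cG_0$ be generated by the original $\cG$ and the random origin. By the inequalities of Pinsker and Cauchy--Schwarz,
\[
\Inf(s_j;Y_j\mid\cG_0)\ge\tfrac12\,\E\big[\E[s_j\mid Y_j,\cG_0]^2\big]\ge\frac{(\E Y)^2}{2\,\E Y^2}.
\]
The signs are independent given $\cG_0$, so the information which $S$ carries about them is at least the sum of these terms. By \eqref{eq:countable} and \eqref{eq:slab-info},
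\[
\frac1{8r}\cdot\frac{(\E Y)^2}{2\,\E Y^2}\le\iota(d)+20Nrd.\qedhere
\]
\end{proof}

\subsection{Proof of the main lemma}

We first show that sparse patterns have a proportionally small effect. For every state of period $r$ and every pattern with values in $\{0,\pm1\}$,
\begin{equation}\label{eq:sparse}
g\langle\xi J\rangle\le r^2d+C_0\,\psi_r(2g)\,\langle|\xi|\rangle,\qquad C_0:=5000.
\end{equation}
To see this, use tiles of side $100r$, which have area $C_0r^2$. Say that a bond is \emph{inside} a tile if the tile contains the disc of radius $3r$ about its midpoint. In each direction, the same fraction $p\ge\frac12$ of the bonds lies inside tiles. Let $F_\Delta$ be the sum of $(g/p)\xi_bJ_b$ over the bonds inside $\Delta$. The reflected copies of any one such function define a pattern, so $\cP(F_\Delta)\le C_0r^2\psi_r(2g)$. The fraction of tiles with $F_\Delta\ne0$ is at most $C_0\langle|\xi|\rangle$.

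Let us keep track of the normalization. A tile contains $C_0$ sites of $r\T$ on average, and $\psi_r$ is defined per such site. The bound on $\cP$ therefore holds in the sharper form $\cP(F_\Delta)\le C_0\psi_r(2g)$, and $\avg F_\Delta=C_0\,g\langle\xi J\rangle$. Lemma~\ref{lem:chess} now gives \eqref{eq:sparse}.

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Let $\theta\in(0,\frac14)$ be a small constant, to be chosen in terms of $\eps$. Put
\[
\delta:=\theta^{3/2}\qquad\text{and}\qquad N:=\lfloor\theta/D\rfloor.
\]
By Proposition~\ref{prop:line}, we may choose $D_*\le\theta$ so that $r\,\iota(4D_*)\le\theta$. In this proof, $C$ denotes absolute constants.

A \emph{window} is a set of $N$ consecutive bonds with a common bisector. The \emph{sum} of a pattern $\xi$ over a window is $(GN)^{-1/2}\sum_b\xi_bJ_b$. In a state of period $r$, its law depends only on the direction of the window. We need two estimates for such a sum $Y$.

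First, if the state satisfies $Nr^2d\le2\theta$, then $d\le4D$. Lemma~\ref{lem:symmetry} therefore gives, for every odd function $\phi$,
\begin{equation}\label{eq:odd}
|\E\phi(Y)|\le C\sqrt{\theta\,\E\phi(Y)^2}.
\end{equation}
Second, in any state of period $r$, for $\xi$ with values in $\{0,\pm1\}$, $\gamma\ge1$ and $0<q\le\frac14$, we have
\begin{equation}\label{eq:tail}
\E\big[|Y|;\,|Y|>\tau\big]\le\frac{2(Nr^2d+4q)}{\gamma},\qquad\text{where }\tau:=8C_0\gamma+\frac{2\log(1/q)}\gamma.
\end{equation}
To prove this, partition the bonds in the direction of $Y$ periodically into windows, with an independent uniform shift which we add to $\cG$. Mark a window with the sign of its sum if that sum exceeds $\tau$ in absolute value, and with $0$ otherwise. Let $p:=\Pr(|Y|>\tau)$. By \eqref{eq:marks} with $\pi(\pm1)=q$, the marks increase $Nr^2d$ by at most $p\log(1/q)+4q$. Apply \eqref{eq:sparse} to the product of $\xi$ and the marks, with $g=\gamma/\sqrt{GN}\ge\sqrt{D/G}$. After multiplying by $N$, we get
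\[
\gamma\,\E\big[|Y|;\,|Y|>\tau\big]\le Nr^2d+4q+p\big(\log(1/q)+4C_0\gamma^2\big).
\]
The last term equals $p\gamma\tau/2$, which is at most half of the left-hand side. This proves \eqref{eq:tail}.

Now consider a state as in the lemma. Replacing $\xi_b$ by the sign of $\E[J_b\mid\cG]$, we may assume that $\xi_b=\pm1$. By symmetry, it suffices to bound the contribution of direction $1$, which is $\sqrt{G/N}\,\E Y$, where $Y$ is the sum of $\xi$ over a window in that direction. The main point is the estimate
\begin{equation}\label{eq:small}
\E|Y|\le C\theta^{1/4},
\end{equation}
which we obtain from the symmetry in the other two directions.

Partition the bonds in direction $1$ into windows as above, and let $s=\pm1$ be the sign of the sum over each window. Since $v_1=v_2+v_3$,
\[
J_{(z,z+rv_1)}=J_{(z,z+rv_2)}+J_{(z+rv_2,z+rv_1)}.
\]
Let the two bonds on the right inherit the values of $\xi$ and $s$ from the bond on the left. Then $\E|Y|=\E Y_2+\E Y_3$, where $Y_j$ is the sum of $s\xi$ over a window in direction $j$. We bound $\E Y_2$; the other term is handled identically.

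If the signs $s$ are added to $\cG$, then $Nr^2d\le\theta+\log2\le1$. Thus \eqref{eq:tail} with $\gamma=\theta^{-1/4}$ and $q=\frac14$ gives
\begin{equation}\label{eq:tail2}
\E\big[|Y_2|;\,|Y_2|>\tau_2\big]\le4\theta^{1/4}\qquad\text{for some }\tau_2\le C\theta^{-1/4}.
\end{equation}
These signs are too expensive for \eqref{eq:odd}, so we add noisy versions instead. Independently for each window of the partition, let $\eta=\pm1$ have conditional mean $\sqrt\theta\,s$. By \eqref{eq:marks} with $\pi$ uniform, adding only the marks $\eta$ leaves $Nr^2d\le2\theta$. Let $Y_2'$ be $\theta^{-1/2}$ times the sum of $\eta\xi$ over the window of $Y_2$. The bonds of this window start on distinct horizontal lines, so they inherit conditionally independent marks. Hence
\begin{equation}\label{eq:noise}
\E(Y_2'-Y_2)^2\le\frac{V_r}{\theta G}\le\theta^{1/2}.
\end{equation}
Let $\phi$ be the nearest-point map from $\R$ to $[-\tau_2,\tau_2]$. By \eqref{eq:odd}, \eqref{eq:noise} and \eqref{eq:tail2},
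\[
\E Y_2\le\E\phi(Y_2')+\E|Y_2'-Y_2|+\E\big[|Y_2|;\,|Y_2|>\tau_2\big]\le C\tau_2\sqrt\theta+5\theta^{1/4}.
\]
This proves \eqref{eq:small}.

Finally, we return to the original state. By \eqref{eq:tail} with $\gamma=1$ and $q=\theta$, we have $\E[|Y|;|Y|>\tau_1]\le10\theta$ for some $\tau_1\le C\log(1/\theta)$. Applying \eqref{eq:odd} to $Y\one_{\{|Y|\le\tau_1\}}$ and using \eqref{eq:small},
\[
\E Y\le10\theta+C\sqrt{\theta\,\tau_1\,\E|Y|}\le C\theta^{5/8}\sqrt{\log(1/\theta)}.
\]
As $N\ge\theta/(2D)$, we conclude that $\langle\xi J\rangle\le C\theta^{1/8}\sqrt{\log(1/\theta)}\sqrt{GD}$. The lemma follows by taking $\theta$ small.
\end{proof}

\section{Proofs of main theorems}\label{sec:theorems}

We apply the main lemma twice. The first application shows that a slope has at least a quadratic cost, and hence that few long paths cross a typical block. With this at hand, the second shows that the cost is more than quadratic.

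\subsection{Gaussian domination}

\begin{prop}\label{prop:gauss}
There exists $G_0$ such that $\psi_r(g)\le G_0g^2$ for both fields, all $r\ge1$ and all $g\ge0$.
\end{prop}

\begin{proof}
Suppose that $\psi_1(g)/g^2$ is unbounded. This ratio is continuous on $(0,\infty)$ and vanishes at infinity. There is therefore a sequence $g\to0$ along which
\[
G:=\frac{\psi_1(g)}{g^2}=\max_{g'\ge g}\frac{\psi_1(g')}{g'^2}\to\infty.
\]
Choose a state and a pattern with $g\langle\xi J\rangle-d\ge Gg^2/2$. Since $2g\langle\xi J\rangle-d\le4Gg^2$, we have $d\le D:=3Gg^2$. Now $D=3\psi_1(g)\to0$ and $V_1\le4$, so Lemma~\ref{lem:main} with $\eps=\frac14$ eventually applies. It gives $g\langle\xi J\rangle\le\frac{\sqrt3}4Gg^2$, a contradiction.

An increment at scale $r$ is an average, over a ball with order $r^2$ sites, of sums of $r$ increments at scale $1$. Hence $\sum_b\xi_bJ_b$ at scale $r$ is a combination of increments at scale $1$ with coefficients at most $C/r$. Randomizing the origin gives $\psi_r(g)\le r^2\psi_1(Cg/r)$, which completes the proof.
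\end{proof}

The \emph{slope} $u$ of a state is the mean horizontal increment of $h$ per unit length. It is the same on every horizontal line, as $h$ is Lipschitz. Define
\[
\Pi(g):=\sup\,(gu-d),
\]
the supremum being over oriented states. We may restrict it to ergodic states of period $1$ with no side information. Since $v_2-v_3=3$, Proposition~\ref{prop:gauss} for the field $h$ gives
\begin{equation}\label{eq:quadratic}
\Pi(g)\le Cg^2,\qquad\text{and hence}\qquad u^2\le4Cd\quad\text{in every oriented state.}
\end{equation}

\subsection{Counting crossings}

From now on, $R$ belongs to $\{2\cdot3^j:j\ge0\}$. Consider the \emph{box} formed by the faces of $S_{0,R}$ whose centers have abscissa in $[0,L]$. A \emph{crossing} of the box, or of the slab, is a component of the restriction of $\omega$ to it which joins $\ell_0$ to $\ell_R$.

For $a\ge0$, define a matrix $A_R(a)$, indexed by the values of $\nabla$ on the bottom and on the top of the box. Its entry is the total weight of the configurations in the box with these values and with $\kappa\equiv+\infty$, where each crossing receives an extra factor $e^a$. No condition is imposed on the left and right sides. The matrix is symmetric, by reflection in $\ell_{R/2}$. Put
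\[
p_R(a):=\limsup_{L\to\infty}\frac1L\log\|A_R(a)\|-fR\qquad\text{and}\qquad\Psi_R(a):=R\max\{p_R(a),0\}.
\]
Thus $\Psi_R(a)$ measures the gain per $R\times R$ block from rewarding crossings.

\begin{lemma}\label{lem:recursion}
There exists $a_0\ge1$, depending only on $n$, such that for all $a\ge a_0$ and all $R$,
\[
\Psi_{3R}(a)\le\tfrac12\Psi_R(a)+3R^2\,\Pi(a/R).
\]
In particular, $\Psi_R(a)\le Ca^2$.
\end{lemma}

\begin{proof}
Define $B_R$ as $A_R(0)$, except that the two ends of each crossing are oriented independently. This raises no ambiguity in the weight, since a crossing has total turning zero. The matrix $B_R$ is also symmetric. Let $Q$ be the diagonal matrix which records the sum of $\nabla$, from left to right, along a horizontal side of the box.

\step{Step 1: aligning the crossings.}
We claim that, entrywise,
\begin{equation}\label{eq:entrywise}
A_{3R}(a)\le e^{CaR}\,B_R\,\big(e^{aQ/2}A_R(0)e^{aQ/2}\big)\,B_R .
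\end{equation}
View the box of height $3R$ as three boxes of height $R$, and consider a configuration in it with $k$ crossings. Each of them begins with a crossing of the bottom box and ends with a crossing of the top box. Reorient it so that its higher side is on the right, but keep the original values of $\nabla$ at its two ends. The result is counted by $B_RA_R(0)B_R$. The map is injective, since the ends record the original orientation, and it preserves the weight by Fact~\ref{fact:turning}.

On each of the two internal interfaces, every crossing now contributes $1$ to $Q$. Loops, and paths with both ends on the top or both on the bottom, contribute $0$. At most $CR$ paths end on the left or right side, and each contributes at least $-1$. Thus $Q\ge k-CR$, which proves \eqref{eq:entrywise}.

\step{Step 2: the outer factors.}
We claim that $\|B_R\|\le\|A_R(a_1)\|$ for some $a_1\ge1$ depending only on $n$. It suffices to compare the traces of large even powers. These are sums over configurations on a cylinder made of boxes. Fix the unoriented configuration and consider one of its components, ignoring the common factors involving $x$.

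If the component contains no crossing of a box, it contributes equally to the two traces. If it contains $j\ge1$ crossings, removing them leaves at most $j+1$ pieces, which are oriented independently in the trace for $B_R$. A piece, together with the crossings adjacent to it, is a simple arc in two consecutive boxes with both ends on the boundary of their union. By Fact~\ref{fact:turning}, the turning of the piece is bounded. The component thus contributes at most $C^{j+1}$ for $B_R$, with $C$ depending only on $n$. For $A_R(a_1)$, its two orientations together contribute at least $e^{a_1j}$. The claim follows.

\step{Step 3: conclusion.}
We bound the norm of the middle factor in \eqref{eq:entrywise} through the trace of its $2L$th power. By Fact~\ref{fact:pressure}, this norm is at most $\exp\big(LR(f+\Pi(a/R)+o(1))\big)$. Therefore,
\[
p_{3R}(a)\le2p_R(a_1)+R\,\Pi(a/R).
\]
The same trace bound gives $p_R(0)\le0$, and $p_R$ is convex by H\"older's inequality. Hence $p_R(a_1)\le(a_1/a)\,p_R(a)$ for $a\ge a_1$, and the recursion holds with $a_0:=12a_1$. The last assertion follows from \eqref{eq:quadratic} and the trivial bound $\Psi_2(a)\le2a$.
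\end{proof}

Consider tiles of side $1000R$. Let $K=K_\Delta$ be the maximal number of disjoint paths of $\omega$ in the tile $\Delta$, each of Euclidean diameter at least $10R$.

\begin{lemma}\label{lem:tile}
For all $a\ge0$ and all $R$, we have $\cP(aK)\le10^6\,\Psi_R(3a)$.
\end{lemma}

\begin{proof}
By Fact~\ref{fact:lift}(a), it suffices to consider oriented states. Let $\rho_1$ be the mean number of crossings of the slabs $S_{jR,(j+1)R}$ per unit area, and define $\rho_2$ and $\rho_3$ likewise for the other two directions. A path of diameter at least $10R$ contains a crossing of one of these slabs, so $\avg K\le|\Delta|(\rho_1+\rho_2+\rho_3)$.

Consider a stack of $L$ boxes of width $L$, and reward each crossing by $e^{3a}$. The entropy of the configuration in the stack plus its expected logarithmic weight is at most the logarithm of the sum of the entries of $A_R(3a)^L$. This is at most $L\log\|A_R(3a)\|+O(L)$. Crossings are finite paths, so their density in the boxes is at least $\rho_1-o(1)$. Dividing by the area, we obtain
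\[
3a\rho_1-d\le p_R(3a)/R\le\Psi_R(3a)/R^2 .
\]
The lemma follows by averaging over the three directions, as $|\Delta|\le10^6R^2$.
\end{proof}

These lemmas control the tail of $K$. Given a state and $a\ge a_0$, we have $\cP(aK)\le C_1a^2$. Mark the tiles on which $K>2C_1a$, at a cost of at most $\log2$ per tile. Apply Lemma~\ref{lem:chess} with $F_\Delta=aK$ on marked tiles and $F_\Delta=0$ on the others. This gives
\begin{equation}\label{eq:ui}
\avg\big(K\one_{\{K>2C_1a\}}\big)\le\frac{2(|\Delta|\,d+\log2)}a.
\end{equation}
Thus $K$ is uniformly integrable over any family of scales and states for which $R^2d$ is bounded.

\subsection{The cost of a small slope}

This is the step which uses that $n>2$.

\begin{prop}\label{prop:slope}
We have $\Pi(g)=o(g^2)$ as $g\to0$. Consequently, $\Psi_R(a)\to0$ as $R\to\infty$ for every $a\ge a_0$.
\end{prop}

\begin{proof}
The second assertion follows from the first and Lemma~\ref{lem:recursion}. If the first fails, there are $\eps_0>0$, a sequence $g\to0$ and ergodic oriented states of period $1$ with $gu-d>\eps_0g^2$. Then $u>\eps_0g$ and $d<gu<u^2/\eps_0$, and $u\to0$ by \eqref{eq:quadratic}. Choose $R\in[1/u,3/u]$, so that $R\to\infty$ and $R^2d$ is bounded. The constants below are uniform along this sequence.

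\step{Step 1: the infinite paths.}
Let $\hat h$ be the height function of the infinite paths alone, with $\hat h(0)=0$. A loop contributes zero to the sum of $\nabla$ over all translates of a given oriented edge. By the mass transport principle, $\hat h$ therefore has slope $u$. In particular, by ergodicity, infinite paths exist almost surely. For one of the vectors $v\in\{v_2,-v_3\}$, we have $\E\hat h(v)\ge u$.

Let $\nu(z)$ be the number of infinite paths which come within distance $3R$ of $z$. It is at most $K_\Delta$ if the disc of radius $20R$ about $z$ lies in $\Delta$. By translation invariance and \eqref{eq:ui}, the variables $\nu(z)$ are uniformly integrable. Each path changes $\hat h$ by one from one of its sides to the other, so
\[
|\hat h(mRv)|\le\sum_{j=0}^{m-1}\nu(jRv).
\]
Hence the variables $\hat h(mRv)/m$, $m\ge1$, are uniformly integrable as well, and their means are at least $1$. There are thus $c>0$ and an integer $C_2\ge1$, independent of $m$, such that
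\[
\Pr\big(m/2\le\hat h(mRv)\le C_2m\big)\ge2c.
\]
Fix a multiple $m$ of $8$ so large that $\Pr(\nu(0)\ge m/8)\le c/2$, and put $y:=mRv$. Call a translate of $\{j+j'e^{i\pi/3}:0\le j,j'<R\}$ a \emph{cell}. With probability at least $c$, we have $m/2\le\hat h(y)\le C_2m$, and $\hat h$ varies by less than $m/8$ on each of the two cells based at $0$ and at $y$.

\step{Step 2: relabelling.}
Let $T\colon\Z\to\Z$ be the sawtooth function with steps $\pm1$ and period $4C_2m$ which is the identity on $[-C_2m,C_2m]$. Let $U$ be independent and uniform modulo $4C_2m$. Label the regions between the infinite paths by $T(\hat h+U)$, and label the insides of the loops as in Fact~\ref{fact:lift}(b). We obtain a state of period $1$ and deficit at most $d$. Since
\[
\sinh(\lambda(j+1))+\sinh(\lambda(j-1))=n\sinh(\lambda j),
\]
the field $\varphi$ is a martingale along nested loops. Only finitely many loops surround each site, as there are infinite paths. Therefore,
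\begin{equation}\label{eq:martingale}
\E\big[\varphi(z)\mid\omega,\hat h,U\big]=\tanh\big(\lambda\,T(\hat h(z)+U)\big).
\end{equation}

Partition $\T$ periodically into cells, with an independent uniform shift. Let $\chi(z)=1$ if $T(\hat h+U)$ is negative throughout the cell containing $z$ and positive throughout the translate of that cell by $y$, and let $\chi(z)=0$ otherwise. By considering the event of Step 1 together with $U=-m/4$, we see that $\Pr(\chi(0)=1)\ge c/(4C_2m)$. By \eqref{eq:martingale},
\begin{equation}\label{eq:modulation}
\E\big[\chi(0)(\varphi(y)-\varphi(0))\big]\ge c_1:=\frac{c\tanh\lambda}{2C_2m}>0.
\end{equation}
We add the partition and $\chi$ to the side information. This costs at most $(\log2)/R^2$, so the deficit of the new state is at most $C_3/R^2$.

\step{Step 3: applying the main lemma.}
We use the field $\Phi=\varphi$. Fix a power $r$ of $3$, which eventually divides $R$. For $|z|\le r$, we have $\Pr(\chi(z)\ne\chi(0))=O(r/R)$. By translation invariance, replacing $\varphi$ by $X_r$ in \eqref{eq:modulation} therefore changes the left-hand side by $O(r/R)$.

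Write $X_r(y)-X_r(0)$ as a sum of $mR/r$ increments, and translate each of them to the origin. This shows that the pattern which gives $X_r(z+rv)-X_r(z)$ the coefficient
\[
\frac r{mR}\sum_{0\le j<mR/r}\chi(z-jrv)\ \in\ [0,1]
\]
satisfies, for large $R$,
\begin{equation}\label{eq:amplitude}
\langle\xi J\rangle\ge\frac{c_1}{2m}\cdot\frac rR.
\end{equation}

Choose $\eps>0$ with $\eps\sqrt{G_0C_3}<c_1/(2m)$, and let $\delta$ be given by Lemma~\ref{lem:main}. Along a subsequence, the laws of the relabelled configurations converge weakly. In the limit, $\varphi$ is a bounded stationary field, so $V_r\to0$ as $r\to\infty$ by the mean ergodic theorem. Fix a power $r$ of $3$ for which the limit has $V_r<\delta G_0$. By continuity, this inequality eventually holds along the subsequence. By Proposition~\ref{prop:gauss}, Lemma~\ref{lem:main} then applies with $G=G_0$ and $D=C_3r^2/R^2\to0$. It gives $\langle\xi J\rangle\le\eps\sqrt{G_0C_3}\,r/R$, which contradicts \eqref{eq:amplitude}.
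\end{proof}

\subsection{Exponential decay of loop lengths}\label{sec:decay}

\begin{proof}[Proof of Theorem~\ref{thm:equilibrium}]
Let $a:=\max\{a_0,1+4\cdot10^{12}\}$. By Lemma~\ref{lem:tile} and Proposition~\ref{prop:slope}, for every $x\in(0,\infty]$ there is an $R$ for which
\begin{equation}\label{eq:criterion}
\cP(aK)<1.
\end{equation}
This also holds at $x=0$, where only the empty loop configuration has positive weight.

We first check that $R$ may be taken bounded in $x$. Allow $\en=-\infty$ for measures which charge forbidden faces. For fixed $R$, the quantity $\cP(aK)+|\Delta|f$ is the supremum of $a\avg K+|\Delta|(\spec+\en)$ over the compact set of measures of period $1000R$. This expression is jointly upper semicontinuous in the measure and in $x\in[0,\infty]$. Moreover, $f$ is a supremum of continuous functions of $x$ with values in $[-\infty,\infty)$, so it is lower semicontinuous. Thus \eqref{eq:criterion} is an open condition on $x$. By compactness, finitely many values of $R$, depending only on $n$, cover all $x$.

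Let $\mu$ be an equilibrium measure. Its lift from Fact~\ref{fact:lift}(a) has deficit zero. Fix $m$ distinct tiles and let $p$ be the probability that $K\ge1$ on all of them. Take disjoint translates of this set of tiles along a sparse lattice of periods of $\mu$, and mark the translates for which the same event occurs. The marks cost at most $p\log(e/p)$ per translate. Apply Lemma~\ref{lem:chess} with $F_\Delta=aK$ on the tiles of marked translates and $F_\Delta=0$ elsewhere. By \eqref{eq:criterion}, we get $(a-1)mp\le p\log(e/p)$, that is,
\begin{equation}\label{eq:peierls}
p\le e^{1-(a-1)m}.
\end{equation}
The same holds for any translate of the tiling.

Call $z\in R\T$ \emph{bad} if the disc of radius $20R$ about $z$ contains a path of $\omega$ of diameter at least $10R$. The tiling has $10^6$ translates by vectors of $R\T$. Each such disc lies in a tile of one of them, and a tile contains at most $10^6$ points of $R\T$. Among any $m$ points of $R\T$, there are therefore at least $m/10^{12}$ whose discs lie in distinct tiles of a single tiling. By \eqref{eq:peierls}, any $m$ given points are all bad with probability at most $e^{1-4m}$.

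There are at most $(5e)^m\le e^{3m}$ connected subsets of $R\T$ of size $m$ containing a given point. If a component of $\omega$ has diameter at least $40R$, then the points of $R\T$ whose Voronoi cells meet it are bad and form a connected set. This excludes infinite paths. Now suppose that a loop of length at least $k\ge CR^2$ surrounds $u$. Then the corresponding set has some size $m\ge k/(CR^2)$, and it lies within distance $CmR$ of $u$. The probability of this is at most
\[
\sum_{m\ge k/(CR^2)}Cm^2e^{-m}.
\]
Since $R$ is bounded in terms of $n$, this proves \eqref{eq:decay}.
\end{proof}

\subsection{Gibbs measures and finite domains}

\begin{proof}[Proof of Theorems~\ref{thm:gibbs} and~\ref{thm:domains}]
Let $x<\infty$. Every loop configuration is the set of interfaces of a two-coloring of the hexagons. Given $\omega$ and $\zeta$, use the coloring of $\omega$ on the hexagons all of whose edges lie in $H$, and the coloring of $\zeta$ on the others. The result agrees with $\zeta$ outside $H$ and differs from $\omega$ on $O(|\partial H|)$ edges of $H$. Hence $Z^\zeta_{H,n,x}$ is at least $e^{-O(|\partial H|)}$ times the total weight of all restrictions of loop configurations to $H$, where only the loops contained in $H$ are counted. The logarithm of this total weight is at least the entropy plus the expected logarithmic weight of any law. Since there are two vertices per hexagon, we obtain, uniformly in $\zeta$,
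\begin{equation}\label{eq:partition}
\log Z^\zeta_{H,n,x}\ge(\sup\cF-o(1))\,|H|/2\qquad\text{as }|\partial H|/|H|\to0.
\end{equation}

The left-hand side equals the entropy of $\Pr^\zeta_{H,n,x}$ plus the expectation of $o_H\log x+L_H\log n$. If $\mu$ is a periodic Gibbs measure, averaging \eqref{eq:partition} over $\zeta\sim\mu$ therefore gives $\cF(\mu)\ge\sup\cF$. Thus Theorem~\ref{thm:gibbs} follows from Theorem~\ref{thm:equilibrium}.

For Theorem~\ref{thm:domains}, translate $\Pr^{\zeta_j}_{H_j,n,x}$ so that a uniformly chosen hexagon of $H_j$ is at the origin. Any subsequential limit $\mu$ is translation invariant. Entropy is subadditive, and at most $|H_j|/l+O(|\partial H_j|)$ loops of length greater than $l$ meet $H_j$. Along the subsequence, the left-hand side of \eqref{eq:partition} is therefore at most $(\cF(\mu)+o(1))|H_j|/2$. So $\mu$ is an equilibrium measure. As $A_k(u)$ depends on finitely many edges, the result follows from Theorem~\ref{thm:equilibrium}.
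\end{proof}

\section{Discussion and open questions}\label{sec:discussion}

We have shown that, in infinite volume, the loops are exponentially small throughout the region $n>2$. Several questions remain.

\subsection*{Boundary effects}
Our arguments only see quantities of the order of the volume, so they cannot detect a single long loop created by the boundary. Does the pointwise bound of \cite{DPSS}, for domains which fit a ground state, hold for all $n>2$? A related problem is to exclude infinite paths in Gibbs measures which are not periodic.

\subsection*{The rate of decay}
Compactness is used in Propositions~\ref{prop:line}, \ref{prop:gauss} and~\ref{prop:slope}, and again for the uniformity in $x$. It would be interesting to make these steps quantitative. By analogy with the random-cluster model as $q\downarrow4$, one may expect the best rate in \eqref{eq:decay} to vanish like $\exp(-C/\sqrt{n-2})$ as $n\downarrow2$.

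\subsection*{The hard-hexagon transition}
For large $n$, it is shown in \cite{DPSS} that the model is disordered when $nx^6$ is small and has three ordered phases when $nx^6$ is large. Theorem~\ref{thm:gibbs} says that the loops stay small across any transition which occurs for $n>2$. It does not say whether the ordered phases exist for every $n>2$, as is expected \cite{GBW}.

\subsection*{Other models}
Section~\ref{sec:main} uses little beyond the fact that the weight is a product of symmetric face weights on the triangular lattice. Its conclusions may be useful for other such models which lack correlation inequalities.

\appendix

\section{Turning angles and free energies}

\begin{proof}[Proof of Fact~\ref{fact:turning}]
A simple closed polygon turns by $\pm2\pi$. Close the arc along the boundary of the convex polygon. The added part and its two corners turn by at most $4\pi$, which gives the first claim. A path of $\HH$ crossing a slab meets both boundary lines at right angles. Traverse it upwards and close it far to the right along three sides of a rectangle. The closed curve is clockwise and the four added corners contribute $-2\pi$, which gives the second claim.
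\end{proof}

\begin{proof}[Proof of Fact~\ref{fact:lift}]
A loop has six more convex than concave corners. If its outer and inner labels are $j$ and $j'$, its weight, apart from the factors involving $x$, is therefore $\cosh(\lambda j')/\cosh(\lambda j)$. When the labels are infinite, it is $e^{\pm\lambda}$. In both cases, the weights of the two orientations sum to $n$.

In a large parallelogram $\Lambda$, fix the restriction of $\omega$ and the values of $\sigma$ on the boundary. It remains to orient the loops contained in $\Lambda$. Summing over their orientations, from the innermost loop outwards, gives a factor $n$ for each loop. By Fact~\ref{fact:turning}, the paths which reach the boundary contribute $e^{O(|\partial\Lambda|)}$.

The conditional entropy of the orientations plus their expected logarithmic weight is at most the logarithm of their total weight. Equality holds when their law is proportional to the weight, which is the case in (a) and (b). The boundary values contribute $o(|\Lambda|)$ to the entropy, by \eqref{eq:countable}. Dividing by $|\Lambda|$, we get $\spec+\en\le\cF(\mu)-2\log(1+x)$, with equality for the two lifts; when $x=\infty$, the last term is absent. Taking the supremum over $\mu$ identifies $f$, and the fact follows.
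\end{proof}

\begin{proof}[Proof of Fact~\ref{fact:pressure}]
Sample a configuration in $\Lambda$ proportionally to its weight. The logarithm of the total weight equals the entropy of $\nabla$ plus the expected logarithmic weight. Translate the configuration by a uniformly chosen period in $\Lambda$, and pass to a subsequential weak limit. The limit is a state, which is oriented if the prescribed label is $+\infty$. The expected logarithmic weight per site converges, by continuity. By subadditivity, the entropy per site is asymptotically at most that of the limit.
\end{proof}

\end{document}
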